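\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1}}

\title{Precision Sampling is Complete for Monotone Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Andoni, Krauthgamer, and Onak [FOCS 2011] solved several data-stream problems with one algorithm, based on {\em Precision Sampling}: multiply the coordinates of the input by random weights, and find the heavy hitters of the result. We prove that, up to a polynomial in the space, no other algorithm is needed for any {\em monotone} norm, meaning any norm on $\R^n$ that depends only on the absolute values of the coordinates. No symmetry among the coordinates is assumed. For every such norm we show:
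\begin{itemize}
\item
A linear sketch of dimension $s$ and approximation $D$ can be replaced by precision sampling with space $(s\eps^{-1}\log n)^{O(1)}$ and approximation $(1+\eps)D$.
\item
The same holds for any $s$-bit algorithm in the unrestricted turnstile model. The new algorithm changes only polylogarithmically many counters per update.
\item
Precision sampling achieves approximation $D$ in space $\tilde O(1+n/D^2)$. This matches the known lower bound for $\ell_\infty$, which is thus the hardest monotone norm at every approximation.
\item
Lower bounds against non-adaptive coordinate queries, on inputs whose entries have comparable magnitudes, imply lower bounds against all linear sketches.
\end{itemize}
The simulation rests on a lemma that holds for every norm: a linear sketch can be made to tolerate Gaussian noise at a signal-to-noise ratio of only $O(\eps^{-1}s\log n)$, while losing a factor $1+\eps$ in approximation.
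\end{abstract}

\section{Introduction}

Many of the norms that we can estimate in a data stream are handled by variants of a single method. Indyk and Woodruff~\cite{IW05} introduced it for the moments $F_k$. Andoni, Krauthgamer, and Onak~\cite{AKO11} reduced it to two steps, a random scaling of the coordinates followed by a heavy-hitters computation, and applied it to $\ell_p$ norms and cascaded norms. Later work showed that this kind of algorithm is nearly optimal for all symmetric norms~\cite{BBCKY17}, and used it to classify most sums of the form $\sum_i g(x_i)$~\cite{BO10,BCWY16}.

Behind these results is the question of which norms can be sketched, and by what means~\cite[Question 5]{IITK06}. The optimality results above all rely on invariance under permuting the coordinates. Without it, the main known tool is the theorem of Andoni, Krauthgamer, and Razenshteyn~\cite{AKR18}, which turns a sketch of size $s$ into an embedding but loses a factor $s$ in approximation. It therefore does not determine what can be approximated within $1+\eps$, or within a constant, in polylogarithmic space.

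In this paper, we show that the two-step algorithm is complete for all {\em monotone} norms. A norm is monotone if $\|x\|\le\|x'\|$ whenever $|x_i|\le|x_i'|$ for all $i$; equivalently, it is invariant under sign changes. Examples are the symmetric norms, cascaded norms of any depth, and norms defined by overlapping groups of coordinates. So is the optimum $\max_{f\in P}\sum_i f_i|x_i|$ of any packing problem $P\subset\R_+^n$, such as the weight of a maximum matching or a maximum cut. Whatever approximation a turnstile algorithm achieves for such a norm, precision sampling achieves it too, up to $1+\eps$, in polynomially related space.

We do not prove this by matching an upper bound to a lower bound. Instead, we read the weights off an arbitrary sketch, and simulate that sketch from the heavy hitters.

\subsection{Streaming Results}

Throughout, $n\ge2$, $D\ge1$, and $w\circ x$ is the entry-wise product. We scale the coordinates so that $\|e_i\|=1$ for all $i$. A monotone norm then satisfies
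\begin{equation}\label{eqn:normalize}
\|x\|_\infty\le\|x\|\le\|x\|_1 .
\end{equation}
A {\em $D$-approximation} is a number in $[\|x\|,D\|x\|]$. It is convenient to work with the decision version: accept if $\|x\|\le1$, and reject if $\|x\|>D$. All random objects are assumed jointly measurable.

\begin{definition}[Linear tester]
A {\em linear $D$-tester of dimension $s$} is a random pair $(A,T)$, where $A\in\R^{s\times n}$ and $T:\R^s\to[0,1]$ is a probability of accepting, such that $\E T(Ax)\ge2/3$ if $\|x\|\le1$, and $\E T(Ax)\le1/3$ if $\|x\|>D$.
\end{definition}

We next formalize the algorithmic scheme of~\cite{AKO11}. As in their Precision Sampling Lemma, the errors are chosen by an adversary.

\begin{definition}[Precision sampler]\label{def:sampler}
A {\em $k$-answer} for $y\in\R^n$ is any pair $(\hat y,\Delta)$ with
\[
\|\hat y-y\|_\infty\le\Delta\le\min\big\{\|y\|_2/\sqrt k,\ \|y\|_1/k\big\}.
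\]
A {\em precision $D$-sampler of width $k$} is a random pair $(w,E)$, where $w\in\R_+^n$ and $E$ is a decision rule, with the following property. For every $x$ with $\|x\|\le1$ (respectively, $\|x\|>D$), with probability at least $2/3$, the rule $E$ accepts (respectively, rejects) all $k$-answers for $w\circ x$.
\end{definition}

The weights may be correlated, and need not be identically distributed. A $k$-answer is obtained with high probability from a linear sketch of $O(k\log n)$ counters: CountSketch~\cite{CCF02} gives $\hat y$, and factor $2$ estimates of $\|y\|_2$ and $\|y\|_1$~\cite{AMS99,Ind06} give $\Delta$. An update to one coordinate changes $O(\log n)$ of these counters.

\begin{description}
\item[Simulating linear sketches:]
For symmetric norms, B{\l}asiok et al.~\cite{BBCKY17} determine the streaming complexity up to polylogarithmic factors, and attain it by subsampling and heavy hitters. Kallaugher, Kapralov, and Price~\cite{KKP18} show that sampling is optimal among sketches for counting subgraphs of bounded-degree graphs. We know of no earlier result of this kind for general monotone norms.

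In Section~\ref{sec:simulation} we turn every linear $D$-tester of dimension $s$ for a monotone norm into a precision $(1+\eps)D$-sampler of width $O(\eps^{-6}s^6\log^7n)$. In particular, a family of monotone norms has $(1+\eps)$-testers of dimension $(\eps^{-1}\log n)^{O(1)}$ if and only if it has precision samplers of such width.

\item[Simulating turnstile algorithms:]
Li, Nguyen, and Woodruff~\cite{LNW14} reduce turnstile algorithms to linear sketches over finite abelian groups. The resulting sketch may be dense and has no evident structure.

In Section~\ref{sec:turnstile} we show that for a monotone norm it can be taken to be CountSketch applied after a diagonal scaling. Hence polylogarithmically many counter changes per update always suffice, at a polynomial cost in space. Like~\cite{LNW14}, this concerns algorithms that are correct on streams of every length; see~\cite{KP20,JLY26} for restricted streams.

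\item[The space--approximation tradeoff:]
A $D$-approximation of $\ell_\infty$ needs $\Omega(n/D^2)$ bits~\cite{SS02,BJKS04}. A matching upper bound for symmetric norms follows from~\cite{BBCKY17}, and John's theorem~\cite{John48} gives the endpoint $D=\Theta(\sqrt n)$ for all norms.

In Section~\ref{sec:tradeoff} we $D$-approximate every monotone norm with $O(nD^{-2}\log^2n+\log n)$ counters. The algorithm uses just two weight vectors, which come from explicit convex programs.

\item[Lower bounds:]
Sketching lower bounds are usually proved through communication complexity. In Section~\ref{sec:lower} we show that for a monotone norm it suffices to fool non-adaptive queries to the coordinates. The same argument shows that our simulation fails without monotonicity.
\end{description}

As in~\cite{LNW14}, the simulations are non-uniform. We count the memory that depends on the stream, and we do not charge for random bits, for generating the weights, or for evaluating the decision rule. The overhead is polynomial, so the simulations are informative only for $s$ below about $n^{1/6}$. We leave open what the best overhead is, and whether the bound $\tilde O(1+n/D^2)$ holds for non-monotone norms.

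\subsection{Conditioning a Sketch}

The obstacle to simulating a sketch by sampling is that a sketch can have an enormous dynamic range. It may cancel a large part of the input exactly and then inspect a tiny remainder, which no sample would see. Our key lemma says that a sketch for a norm never needs to do this.

Fix $\delta=10^{-3}$ for the rest of the paper. Call $F:\R^d\to[0,1]$ a {\em smoothed test} if $F(v)=\E_\gamma T(v+\gamma)$ for some $T:\R^d\to[0,1]$, where $\gamma$ is a standard Gaussian vector.

\begin{lemma}[Conditioning Lemma]\label{lem:conditioning}
Fix $\eps\in(0,1]$ and a norm satisfying~\eqref{eqn:normalize}, not necessarily monotone, that has a linear $D$-tester of dimension $s$. Then there are $d=O(s)$, a number $1\le R\le O(\eps^{-1}s\log n)$, and a random pair $(B,F)$, where $B\in\R^{d\times n}$ and $F$ is a smoothed test, with the following properties.
\begin{description}
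\item[Accuracy:]
$\E F(Bx)\ge1-2\delta$ if $\|x\|\le1$, and $\E F(Bx)\le2\delta$ if $\|x\|>(1+\eps)D$.
\item[Cost:]
$\Pr[\|Bx\|_2>R]\le\delta$ if $\|x\|\le1$. Moreover, every column of $B$ has length at most $nR$.
\end{description}
\end{lemma}

The noise in the lemma is built from about $s\log n$ vectors of the unit ball. By the triangle inequality, a small random combination of them barely changes the norm. We choose them so that, as seen by the sketch, they dominate every other vector of the ball.

The weights of our sampler are the column lengths of $B$, each divided by $\sqrt{u_i}$ for a uniform $u_i\in(0,1]$. Monotonicity lets us give the input random signs. Then the small coordinates affect a smoothed test essentially only through their variance, and a sample of them has the same effect.

\subsection{Connection to Embeddings and to Other Techniques}

By~\cite{AKR18}, a sketch of size $s$ and approximation $D$ for any norm yields an embedding into $\ell_{1-\eps}$ with distortion $O(sD/\eps)$. That theorem also covers non-linear sketches, which ours does not. It preserves the size and pays in approximation, whereas we preserve the approximation and pay in size. A criterion that is insensitive to constant distortion, such as bounded type or embeddability, cannot preserve the approximation: Section~\ref{sec:lower} gives a monotone norm within a factor $6D$ of $\ell_1$ whose $D$-approximation needs polynomial dimension.

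Several ingredients are borrowed. The log-determinant potential of Section~\ref{sec:conditioning} is the one behind John's ellipsoid and optimal designs~\cite{John48,KW60}. Section~\ref{sec:simulation} uses Lindeberg's replacement method (see, e.g.,~\cite{MOO10}) and a softened form of the threshold estimator underlying Priority Sampling~\cite{DLT07}. Passing from discrete to real sketches by adding noise, as in Section~\ref{sec:turnstile}, appears in other forms in~\cite{GLWYZ25,JLY26}. The weights in Section~\ref{sec:tradeoff} are those of Lozanovskii~\cite{Loz69} and John~\cite{John48}.

\section{Proof of the Conditioning Lemma}\label{sec:conditioning}

Take the majority of $O(1)$ independent copies of the tester, to get a tester $(A,T_0)$ with error at most $\delta$. Enlarging the row space and changing its basis lose no information. We may therefore assume that $A$ has exactly $d$ rows, which are orthonormal, where $d\le n$ and $d=O(s)$.

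\myparagraph{The noise.}
For vectors $v_1,\ldots,v_r$ in the unit ball, define
\[
C=n^{-2}I+\sum_{j=1}^r v_jv_j^{\top},\qquad S=ACA^{\top}.
\]
The matrix $C$ is deterministic, and $S$ is random and positive definite. We choose the vectors greedily, starting from $r=0$. As long as some $v$ with $\|v\|\le1$ has $\Pr_A[\|S^{-1/2}Av\|_2>1]>\delta$, we append it to the list.

\begin{claim}
The process stops with $r=O(s\log n)$.
\end{claim}
\begin{proof}
Consider the potential $\E_A\ln\det S$. Appending $v$ multiplies $\det S$ by $1+\|S^{-1/2}Av\|_2^2$, so each step raises the potential by at least $\delta\ln2$. Initially $S=n^{-2}I$. By~\eqref{eqn:normalize} we have $\|v_j\|_2^2\le n$, so after $r$ steps all eigenvalues of $S$ are at most $n^{-2}+rn$. Thus $r\delta\ln2\le d\ln(1+rn^3)$. Since $d\le n$, this gives $r=O(d\log n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conditioning}]
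Use the final list. Let $Z=g/n+\sum_j\xi_jv_j$, where $g\in\R^n$ and $\xi\in\R^r$ are standard Gaussian vectors, independent of each other and of $(A,T_0)$. Then $Z$ has covariance $C$. By the triangle inequality and~\eqref{eqn:normalize}, $\E\|Z\|\le1+r$.

Set $\eps'=\eps/3$ and $R=(r+1)/(\eps'\delta)$, so that $\Pr[\|Z/R\|>\eps']\le\delta$. Define
\[
B=(1-\eps')R\cdot S^{-1/2}A,\qquad T(v)=T_0\big(S^{1/2}v/R\big),
\]
and let $F$ be the smoothed test given by $T$. The first part of the cost property is the stopping rule. The second holds because $S\succeq n^{-2}I$ and $A$ has operator norm $1$.

For accuracy, note that conditioned on $(A,T_0)$, the vector $\gamma=S^{-1/2}AZ$ is standard Gaussian. Also
\[
T(Bx+\gamma)=T_0(Ax'),\qquad\text{where } x'=(1-\eps')x+Z/R .
\]
Hence $\E F(Bx)=\E T_0(Ax')$, and $x'$ is independent of $(A,T_0)$. Suppose that $\|Z/R\|\le\eps'$. If $\|x\|\le1$, then $\|x'\|\le1$. If $\|x\|>(1+\eps)D$, then
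\[
\|x'\|>(1-\eps')(1+3\eps')D-\eps'\ge(1+\eps')D-\eps'\ge D.
\]
In both cases the total error is at most $2\delta$.
\end{proof}

\section{Applications I: Simulating Linear Sketches}\label{sec:simulation}

We now prove our main theorem.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$ and a monotone norm on $\R^n$. If the norm has a linear $D$-tester of dimension $s$, then it has a precision $(1+\eps)D$-sampler of width $k=O(\eps^{-6}s^6\log^7n)$.
\end{theorem}

\subsection{Three Tools}

First, let $F$ be a smoothed test and $h$ a unit vector. Differentiating the Gaussian density gives $\partial_h^jF(v)=\E[T(v+\gamma)\mathrm{He}_j(\langle h,\gamma\rangle)]$, where $\mathrm{He}_j$ is the $j$th Hermite polynomial. By Cauchy--Schwarz,
\begin{equation}\label{eqn:derivatives}
|\partial_hF|\le1\qquad\text{and}\qquad|\partial_h^4F|\le\sqrt{4!}<5.
\end{equation}

Second, let $u_1,\ldots,u_n$ be uniform in $(0,1]$, and fix $\lambda_i\ge0$. With probability at least $1-2\delta$,
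\begin{equation}\label{eqn:weights}
\sum_i\lambda_i/u_i\le\delta^{-1}\ln(n/\delta)\sum_i\lambda_i .
\end{equation}
Indeed, all $u_i$ exceed $\delta/n$ with probability at least $1-\delta$. The terms with $u_i>\delta/n$ have expected sum $\ln(n/\delta)\sum_i\lambda_i$, and Markov's inequality applies. This is the cost calculation of~\cite{AKO11}.

Third, we need an unbiased rounding of small values that is stable under adversarial errors. Its construction is in Appendix~\ref{apx:rounding}.

\begin{lemma}\label{lem:rounding}
For every $\eta>0$ there is a function $\psi:[0,\infty)\times(0,1]\to[0,\infty)$ such that:
\begin{enumerate}
\item[(a)] For every $u$, the function $\psi(\cdot,u)$ is $6$-Lipschitz and vanishes on $[0,\eta]$.
\item[(b)] Let $\alpha\ge0$, let $u$ be uniform in $(0,1]$, and let $\beta=\psi(\alpha/\sqrt u,u)$. Then $\E\beta^2=\alpha^2$. If $\alpha\ge2\eta$ then $\beta=\alpha$, and otherwise $\beta\le2\eta$.
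\end{enumerate}
\end{lemma}

\subsection{The Sampler}

Take $(B,F)$ and $R$ from Lemma~\ref{lem:conditioning}. Write the $i$th column of $B$ as $\tau_ih_i$, where $\tau_i\ge0$ and $h_i$ is a unit vector. The parameters are
\[
H=100R,\qquad Q_1=7(H+1)^2,\qquad \eta^2=\frac{\delta}{2Q_1},\qquad m=\frac{4Q_1}{\delta\eta^2},
\]
\[
\Delta_0=\frac1{60\sqrt m},\qquad k=\left\lceil\frac{8R^2\ln(n/\delta)}{\delta\Delta_0^2}\right\rceil .
\]
Thus $\Delta_0\le\eta/2$, $m=O(R^4)$, and $k=O(R^6\log n)$, which is the claimed width. The sampler is Alg.~\ref{alg:sampler}. There and below, $\sigma$ is uniform in $\{-1,+1\}^n$.

\begin{algorithm}[!h]
\caption{Precision sampler obtained from a linear tester.}\label{alg:sampler}
Draw $(B,F)$ and independent uniform $u_1,\ldots,u_n\in(0,1]$. Set $w_i=\tau_i/\sqrt{u_i}$.\\
Obtain a $k$-answer $(\hat y,\Delta)$ for $y=w\circ x$.\\
If $\Delta>\Delta_0$ or $\|\hat y\|_\infty>H$, reject.\\
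Accept if and only if $\Phi(\hat y)\ge1/2$, where $\Phi(z)=\E_\sigma F\big(\sum_i\sigma_i\,\psi(|z_i|,u_i)\,h_i\big)$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x$, and let $\alpha_i=\tau_i|x_i|$ and $Q=\sum_i\alpha_i^2$. These depend on $B$ but not on $u$, and $|y_i|=\alpha_i/\sqrt{u_i}$. We show in turn that $Q$ is small on the unit ball, that $\Phi(y)$ simulates the tester when $Q$ is small, and that the adversary has little effect on $\Phi$.

\begin{claim}\label{clm:energy}
If $\|x\|\le1$, then $\Pr[Q>2R^2]\le12\delta$.
\end{claim}
\begin{proof}
For fixed $B$, the variable $V=\|B(\sigma\circ x)\|_2^2$ has mean $Q$ and variance $2\sum_{i\ne j}\alpha_i^2\alpha_j^2\langle h_i,h_j\rangle^2\le2Q^2$. By the Paley--Zygmund inequality, $\Pr_\sigma[V\ge Q/2]\ge1/12$. Hence $\Pr[Q>2R^2]\le12\Pr[V>R^2]$. By monotonicity every $\sigma\circ x$ is in the unit ball, so the cost property gives $\Pr[V>R^2]\le\delta$.
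\end{proof}

\begin{claim}\label{clm:invariance}
Fix $(B,F)$ with $Q\le Q_1$. Then $\big|\E_u\Phi(y)-\E_\sigma F(B(\sigma\circ x))\big|\le\delta$.
\end{claim}
\begin{proof}
Let $\beta_i=\psi(|y_i|,u_i)$. The two expectations are $\E F(\sum_i\sigma_i\beta_ih_i)$ and $\E F(\sum_i\sigma_i\alpha_ih_i)$. We replace $\alpha_i$ by $\beta_i$ for one index at a time. If $\alpha_i\ge2\eta$, nothing changes.

Otherwise, let $v$ be the current sum of the other terms, which is independent of $(\sigma_i,u_i)$. Expand $t\mapsto F(v+th_i)$ to third order at $0$. The variables $\sigma_i\alpha_i$ and $\sigma_i\beta_i$ have the same first three moments, namely $0,\alpha_i^2,0$. Both are bounded by $2\eta$, so both have fourth moment at most $4\eta^2\alpha_i^2$. By~\eqref{eqn:derivatives}, the replacement changes the expectation by at most $\frac5{24}\cdot8\eta^2\alpha_i^2\le2\eta^2\alpha_i^2$. The total change is at most $2\eta^2Q_1=\delta$.
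\end{proof}

\begin{claim}\label{clm:adversary}
Fix $(B,F)$ with $Q\le Q_1$. With probability at least $1-\delta$ over $u$, every $\hat y$ with $\|\hat y-y\|_\infty\le\Delta_0$ satisfies $|\Phi(\hat y)-\Phi(y)|\le0.1$.
\end{claim}
\begin{proof}
Let $J=\{i:|y_i|\ge\eta/2\}$. Since $\Pr[i\in J]\le4\alpha_i^2/\eta^2$, we have $|J|\le m$ with probability at least $1-\delta$. Assume this, and let $\kappa_i=\psi(|\hat y_i|,u_i)-\psi(|y_i|,u_i)$. By Lemma~\ref{lem:rounding}(a) and $\Delta_0\le\eta/2$, we have $\kappa_i=0$ outside $J$ and $|\kappa_i|\le6\Delta_0$ on $J$. Since $F$ is $1$-Lipschitz,
\[
|\Phi(\hat y)-\Phi(y)|\le\E_\sigma\Big\|\sum_i\sigma_i\kappa_ih_i\Big\|_2\le\Big(\sum_i\kappa_i^2\Big)^{1/2}\le6\Delta_0\sqrt m=0.1 .\qedhere
\]
\end{proof}

We can now finish the proof. Suppose first that $\|x\|\le1$. By Claim~\ref{clm:energy}, $Q\le2R^2$ except with probability $12\delta$. Given this bound, \eqref{eqn:weights} shows that $\|y\|_2/\sqrt k\le\Delta_0/2$ except with probability $2\delta$. Likewise $\Pr[\|y\|_\infty>H-1]\le Q/(H-1)^2\le\delta$. Outside these events, no $k$-answer is rejected in Step~3.

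By monotonicity, the accuracy property applies to every $\sigma\circ x$. Together with Claim~\ref{clm:invariance}, it gives
\[
\E\big[(1-\Phi(y))\cdot\mathbf 1_{Q\le Q_1}\big]\le3\delta .
\]
So the event that $Q\le Q_1$ and $\Phi(y)<0.6$ has probability at most $8\delta$. By Claim~\ref{clm:adversary}, all $k$-answers are accepted with probability at least $1-24\delta$.

Suppose next that $\|x\|>(1+\eps)D$. If $Q>Q_1$, then
\[
\Pr_u\big[\|y\|_\infty\le H+1\big]=\prod_i\max\Big\{0,\,1-\frac{\alpha_i^2}{(H+1)^2}\Big\}\le e^{-7}\le\delta .
\]
When $\|y\|_\infty>H+1$, Step~3 rejects every answer, because $\Delta_0\le1$. For the case $Q\le Q_1$, accuracy and Claim~\ref{clm:invariance} give $\E[\Phi(y)\cdot\mathbf 1_{Q\le Q_1}]\le3\delta$. So the event that $Q\le Q_1$ and $\Phi(y)\ge0.4$ has probability at most $8\delta$. By Claim~\ref{clm:adversary}, all $k$-answers are rejected with probability at least $1-10\delta$.
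\end{proof}

The type of the norm, which governs the space bounds of~\cite{AKO11}, governs our overhead as well. If the norm has Gaussian type $p\in[1,2]$ with constant $O(1)$, then $\E\|Z\|=O(1+r^{1/p})$ in Section~\ref{sec:conditioning}, and the factor $s^6$ improves to $s^{6/p}$.

\section{Applications II: Simulating Turnstile Algorithms}\label{sec:turnstile}

An {\em $s$-bit turnstile algorithm} is a distribution over deterministic automata with at most $2^s$ states, which read updates $\pm e_i$ and whose output depends on the final state. It {\em $D$-approximates the norm up to $M$} if, on every stream whose sum $x$ has $\|x\|_\infty\le M$, it outputs a $D$-approximation with probability at least $2/3$.

\begin{theorem}\label{thm:turnstile}
Fix $\eps\in[1/n,1]$, $M\ge10^7n^3/\eps$, and a monotone norm satisfying~\eqref{eqn:normalize}. Suppose that an $s$-bit turnstile algorithm $D$-approximates the norm up to $M$. Then $O(\log(\eps^{-1}\log M))$ independent copies of a precision sampler, together with a test for $x=0$, give a $(1+\eps)D$-approximation up to $M$. They use $\eps^{-6}s^6\log^{O(1)}M$ bits, and change $\log^{O(1)}M$ counters per update.
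\end{theorem}

\subsection{From Bits to Real Measurements}

We use the following form of the reduction of~\cite{LNW14}. For completeness, Appendix~\ref{apx:lattice} gives a proof.

\begin{lemma}\label{lem:lattice}
Consider finitely many automata, each with at most $2^s$ states. For each $x\in\Z^n$ there is a random stream with sum $x$, and for each automaton there is a subgroup $\Lambda\subseteq\Z^n$ of index at most $2^s$, such that the distribution of the automaton's final state depends only on $x+\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:real}
Fix $\eps\in(0,1]$ and a norm satisfying~\eqref{eqn:normalize}. If an $s$-bit turnstile algorithm $D$-approximates it up to $10^6n^3/\eps$, then it has a linear $(1+\eps)D$-tester of dimension $O(s)$.
\end{lemma}
\begin{proof}
Let $L=900n^2/\eps$. Run $O(1)$ copies of the algorithm so that their median errs with probability at most $0.01$, and accept if the median is at most $(1+\eps/3)DL$. This uses $s'=O(s)$ bits, and there are only finitely many such automata. We may assume that $s'<n$, since otherwise the identity matrix is a tester.

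We round real inputs to integers in a way that suppresses high frequencies. Write $e(t)=\exp(2\pi\sqrt{-1}\,t)$. Let $h$ be the symmetric tent function supported on $[-\frac1{8n},\frac1{8n}]$ with $\int h^2=1$, so that $\int(h')^2=192n^2$. For $t\in\R$ and $j\in\Z$, put
\[
p_t(j)=\Big|\int h(\phi)\,e(\phi(t-j))\,d\phi\Big|^2 .
\]
Apply Parseval's identity on $[-\frac12,\frac12]$ to $h(\phi)e(\phi t)$, to its translates, and to $h'(\phi)e(\phi t)$. It shows that $p_t$ is a probability distribution, and that for $|\theta|\le1/2$,
\[
\sum_jp_t(j)e(\theta j)=e(\theta t)K(\theta),\qquad \sum_jp_t(j)(j-t)^2=\frac{192n^2}{4\pi^2}\le5n^2 .
\]
Here $K(\theta)=\int h(\phi+\theta)h(\phi)\,d\phi$, which vanishes for $|\theta|\ge\frac1{4n}$. Given $x\in\R^n$, draw $X\in\Z^n$ with independent coordinates $X_i\sim p_{Lx_i}$. Then $\E\|X-Lx\|_1\le3n^2$, so $\|X-Lx\|_1\le\eps L/3$ with probability at least $0.99$.

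Fix an automaton, and feed it the random stream for $X$ from Lemma~\ref{lem:lattice}. Its probability of accepting is determined by the distribution of $X+\Lambda$. That distribution is determined by the numbers
\[
\E\,e(\langle\theta,X\rangle)=e(L\langle\theta,x\rangle)\prod_iK(\theta_i),
\]
where $\theta\in(-\frac12,\frac12]^n$ ranges over the characters of $\Z^n/\Lambda$. Only characters with $\|\theta\|_\infty<\frac1{4n}$ contribute.

These short vectors span a real subspace of dimension at most $s'$. Otherwise $s'+1$ of them would be linearly independent, and their subset sums would be $2^{s'+1}$ distinct characters in $(-\frac14,\frac14)^n$, although there are at most $2^{s'}$ characters. Let the rows of $A$ span this subspace. The probability of accepting is then a function $T(Ax)$.

If $\|x\|_2\le1000\sqrt n$ and $\|X-Lx\|_1\le\eps L/3$, then $X$ is in the range of the algorithm. In that case $\|x\|\le1$ implies $\|X\|\le(1+\eps/3)L$, and $\|x\|>(1+\eps)D$ implies $\|X\|>(1+\eps/3)DL$. So $(A,T)$ errs with probability at most $0.02$ on such $x$.

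To handle longer vectors, add one standard Gaussian measurement, and reject if it exceeds $10\sqrt n$ in absolute value. A vector of the unit ball passes this test with probability at least $0.99$. A vector with $\|x\|_2>1000\sqrt n$ passes it with probability at most $0.01$.
\end{proof}

\subsection{Space and Update Cost}

\begin{proof}[Proof of Theorem~\ref{thm:turnstile}]
Apply Lemma~\ref{lem:real} and Theorem~\ref{thm:main}, each with $\eps/10$. This gives a precision $D'$-sampler with $D'=(1+\eps/10)^2D$. If $(\hat y,\Delta)$ is a $k$-answer for $w\circ x$, then $(\hat y/t,\Delta/t)$ is one for $w\circ x/t$. So one sketch can be tested against every threshold $t$.

A non-zero input has $1\le\|x\|\le nM$. We use the $O(\eps^{-1}\log M)$ thresholds $t=(1+\eps/10)^j$ in $[1,2nM]$. The majority over the copies is correct for all of them with probability at least $0.9$. The smallest accepted $t$ then satisfies $\|x\|\le D't$ and $t\le(1+\eps/10)\|x\|$. We output $D't$, unless a standard fingerprint reports that $x=0$.

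It remains to bound the precision. We have $\tau_i\le nR$, and we may assume $s\le M$, so all weights are at most $M^{O(1)}$ with high probability. Round them down to multiples of $\Delta_0/(2M)$. This moves each $y_i$ toward zero by at most $\Delta_0/2$, and we compensate by passing $\Delta/t+\Delta_0/2$ to the decision rule. The proof of Theorem~\ref{thm:main} still applies, since it needs only that the reported bound is valid, and is at most $\Delta_0$ when $\|y\|_2/\sqrt k\le\Delta_0/2$. Each copy therefore keeps $O(k\log n)$ counters of $O(\log M)$ bits, stored modulo a large enough integer, and an update changes $O(\log n)$ of them.
\end{proof}

\section{Applications III: The Optimal Tradeoff}\label{sec:tradeoff}

We now give a direct algorithm, which does not start from an existing sketch.

\begin{theorem}\label{thm:tradeoff}
Fix a monotone norm on $\R^n$ and $D\ge1$. There is a randomized linear function $L:\R^n\to\R^S$, with $S=O(nD^{-2}\log^2n+\log n)$, and an estimation algorithm that, for every $x\in\R^n$, computes from $Lx$ a $D$-approximation to $\|x\|$ with probability at least $2/3$.
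\end{theorem}

The algorithm uses two classical scalings~\cite{Loz69,John48}, whose short proofs we recall.

\begin{lemma}\label{lem:scalings}
For every monotone norm there are positive vectors $a,c\in\R^n$ such that, for all $v\in\R^n$,
\[
\|a\circ v\|_1/n\le\|v\|\le\|a\circ v\|_\infty,\qquad \|c\circ v\|_2/\sqrt n\le\|v\|\le\|c\circ v\|_2 .
\]
\end{lemma}
\begin{proof}
Let $P\subset\R_+^n$ be compact and convex and contain a positive vector, and let $t$ maximize $\sum_i\ln t_i$ over $P$. Differentiating toward any $z\in P$ gives $\sum_iz_i/t_i\le n$.

First let $P$ be the non-negative part of the unit ball, and set $a_i=1/t_i$. The inequality just proved gives $\|a\circ v\|_1\le n\|v\|$. Since $|v_i|\le\|a\circ v\|_\infty t_i$, monotonicity gives $\|v\|\le\|a\circ v\|_\infty$.

Next let $P$ be the convex hull of $\{f\circ f:\|f\|_*\le1\}$, where $\|\cdot\|_*$ is the dual norm, and set $c_i=\sqrt{nt_i}$. Each such $f$ satisfies $\sum_if_i^2v_i^2\le(\sum_i|f_iv_i|)^2\le\|v\|^2$, so $\|c\circ v\|_2^2\le n\|v\|^2$. Each also satisfies $\sum_if_i^2/c_i^2\le1$, so $\langle f,v\rangle\le\|c\circ v\|_2$ by Cauchy--Schwarz.
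\end{proof}

For $D<8$ we simply store $x$. Otherwise we use Alg.~\ref{alg:tradeoff}, with $k=\lceil\zeta nD^{-2}\log n\rceil$ for a large constant $\zeta$.

\begin{algorithm}[!h]
\caption{$D$-approximation of an arbitrary monotone norm.}\label{alg:tradeoff}
Draw independent uniform $u_i\in(0,1]$. Let $y_i=a_ix_i/u_i$ and $y_i'=c_ix_i/\sqrt{u_i}$.\\
Obtain $k$-answers $(\hat y,\Delta)$ for $y$ and $(\hat y',\Delta')$ for $y'$.\\
Obtain $N_1\in[\frac12,1]\cdot\|a\circ x\|_1$ and $N_2\in[\frac12,1]\cdot\|c\circ x\|_2$.\\
Let $z_i=\max\big\{0,\ (|\hat y_i|-\Delta)u_i/a_i,\ (|\hat y_i'|-\Delta')\sqrt{u_i}/c_i\big\}$.\\
Output $D\cdot N$, where $N=\max\{N_1/n,\ N_2/\sqrt n,\ \|z\|\}$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Steps 2 and 3 use $O(k\log n)$ counters and succeed with probability at least $0.99$. Assume that they do. Then $0\le z_i\le|x_i|$, so $N\le\|x\|$ by monotonicity and Lemma~\ref{lem:scalings}. By homogeneity, it remains to show that $N\ge1/D$ with good probability when $\|x\|=1$.

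If $\|a\circ x\|_1\ge2n/D$ or $\|c\circ x\|_2\ge2\sqrt n/D$, we are done. Otherwise~\eqref{eqn:weights} gives $\|y\|_1=O(nD^{-1}\log n)$ and $\|y'\|_2^2=O(nD^{-2}\log n)$, except with probability $4\delta$. For large $\zeta$ we then have
\begin{equation}\label{eqn:errors}
\Delta\le D/6400\qquad\text{and}\qquad(\Delta')^2\le1/25600 .
\end{equation}

Choose $f\ge0$ with $\|f\|_*=1$ and $\sum_if_i|x_i|=1$, and call $p_i=f_i|x_i|$ the {\em mass} of $i$. The mass of a set $I$ is at most $\|x_I\|$, where $x_I$ is the restriction of $x$ to $I$. Call $i$ {\em good} if
\[
a_i|x_i|\ge1/4\qquad\text{and}\qquad c_i^2x_i^2\ge p_i/4 .
\]

\begin{claim}
The good indices have mass at least $1/2$.
\end{claim}
\begin{proof}
The set $I$ where the first condition fails has mass at most $\|a\circ x_I\|_\infty\le1/4$. If the set $I'$ where the second fails has mass $\mu$, then $\mu\le\|c\circ x_{I'}\|_2\le\sqrt\mu/2$, so $\mu\le1/4$.
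\end{proof}

Call a good index {\em sampled} if $u_i\le400\max\{1/D,p_i\}$. By~\eqref{eqn:errors}, a sampled index has $|y_i|\ge4\Delta$ or $|y_i'|\ge4\Delta'$, and hence $z_i\ge|x_i|/2$. Since $\|z\|\ge\langle f,z\rangle$, it suffices to show that the sampled indices have mass at least $2/D$. This event depends only on $u$, and we distinguish two cases.

Suppose the good indices with $p_i\ge2/D$ have mass at least $1/4$. Then one of them is sampled, except with probability $e^{-400/4}$.

Otherwise, the good indices with $p_i<2/D$ have mass at least $1/4$. Let $W$ be the mass of those among them with $u_i\le400/D$. If $D\le400$, then $W\ge1/4\ge2/D$. If $D>400$, then $\E W\ge100/D$ and $\mathrm{Var}\,W\le(2/D)\E W$. By Chebyshev's inequality, $W\ge50/D$ except with probability $0.08$. A union bound completes the proof.
\end{proof}

\section{Lower bounds from non-adaptive queries}\label{sec:lower}

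Precision samplers are much easier to fool than general sketches.

\begin{theorem}\label{thm:lower}
Fix any norm on $\R^n$, $\rho>0$, $C\ge1$, and an integer $q\le n$. Let $\mu_0,\mu_1$ be distributions on vectors with $\rho\le|x_i|\le C\rho$ for all $i$, such that $\Pr_{\mu_0}[\|x\|\le1]\ge0.95$ and $\Pr_{\mu_1}[\|x\|>D]\ge0.95$. Suppose that their marginals on every set of $q$ coordinates are within total variation distance $1/4$. Then every precision $D$-sampler has width $k>q/C^2$.

If the norm is monotone, $\eps\in(0,1]$, and $D\ge1+\eps$, then every linear $\frac D{1+\eps}$-tester has dimension $\Omega\big(\eps(q/C^2)^{1/6}/\log^{7/6}n\big)$.
\end{theorem}
\begin{proof}
Given $w$, let $\Delta=\rho\min\{\|w\|_2/\sqrt k,\|w\|_1/k\}$ and $I=\{i:C\rho w_i>\Delta\}$. Then $|I|\le C^2k$. Let $\hat y$ agree with $w\circ x$ on $I$ and vanish elsewhere. The pair $(\hat y,\Delta)$ is a $k$-answer, and it depends on $x$ only through $x_I$.

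If $C^2k\le q$, the probabilities of accepting this answer under $\mu_0$ and $\mu_1$ differ by at most $1/4$. But correctness forces them to differ by at least $2\cdot0.95\cdot\frac23-1>\frac14$. The second assertion follows from Theorem~\ref{thm:main}.
\end{proof}

Lemma~\ref{lem:real} carries such bounds over to turnstile algorithms. We close with two examples.

\myparagraph{Monotonicity is needed.}
The norm $\max\{\|x\|_2,|\sum_ix_i|\}/(5\sqrt n)$ has a linear $2$-tester of dimension $O(1)$. Fix $D\le\sqrt n/20$. Let $\mu_0$ and $\mu_1$ have independent $\pm1$ coordinates, with means $0$ and $10D/\sqrt n$ respectively. By Chebyshev's and Pinsker's inequalities, Theorem~\ref{thm:lower} applies with $q=\lfloor\Omega(n/D^2)\rfloor$. So every precision $D$-sampler for this norm has width $\Omega(n/D^2)$.

\myparagraph{Small distortion is not enough.}
Fix a constant $D$, and let $p=1/(6D)$. Let $\mathcal F$ consist of $\lceil e^{\nu n}\rceil$ independent random sets, each containing every coordinate independently with probability $p$, where $\nu=\nu(p)>0$ is small. The monotone norm
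\[
\|x\|=\max\Big\{p\|x\|_1,\ \max_{I\in\mathcal F}\|x_I\|_1\Big\}
\]
is within a factor $6D$ of $\ell_1$. Let $x^I$ equal $1/p$ on $I$ and $1$ elsewhere. By Chernoff and union bounds, with probability $1-o(1)$ we have $\|x^I\|\ge0.9n$ for all $I\in\mathcal F$, while $\|x^J\|\le2.2pn$ for a fresh random set $J$. The ratio of these bounds exceeds $2D$.

On any $q=\lfloor\nu n/2\rfloor$ coordinates there are $2^q=o(|\mathcal F|)$ patterns. So the empirical distribution of $\mathcal F$ there is within distance $1/4$ of the distribution of $J$, except with probability $e^{-\Omega(|\mathcal F|)}$. Hence a single family works for all sets of $q$ coordinates. After rescaling, Theorem~\ref{thm:lower} with $\eps=1$ shows that every linear $D$-tester for this norm has dimension $n^{\Omega(1)}$.

\appendix

\section{The rounding function}\label{apx:rounding}

\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
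Let $\varrho(t)=2(t-\eta)/\eta^2$, which is a probability density on $[\eta,2\eta]$. Define
\[
\psi(z,u)^2=\int_\eta^{2\eta}\mathbf 1_{t\le z}\cdot\max\{uz^2,t^2\}\,\varrho(t)\,dt .
\]

For (b), put $z=\alpha/\sqrt u$. For fixed $t$, the expectation over $u$ of $\mathbf 1_{t\le z}\max\{uz^2,t^2\}$ is
\[
\min\{1,\alpha^2/t^2\}\cdot\max\{\alpha^2,t^2\}=\alpha^2 .
\]
If $\alpha\ge2\eta$, this quantity equals $\alpha^2$ for every $u$. Otherwise it is at most $4\eta^2$.

For (a), the function $\psi(\cdot,u)$ is continuous and non-decreasing, and it vanishes on $[0,\eta]$. For $z\ge2\eta$ it is the $L_2(\varrho)$ norm of $t\mapsto\max\{\sqrt u\,z,t\}$, so it is $1$-Lipschitz there. For $\eta<z<2\eta$ we have $\psi^2\ge(z-\eta)^2$, and
\[
\partial_z(\psi^2)\le z^2\varrho(z)+2z\int_\eta^z\varrho(t)\,dt\le8(z-\eta)+4(z-\eta).
\]
Hence $\partial_z\psi=\partial_z(\psi^2)/(2\psi)\le6$.
\end{proof}

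\section{From automata to subgroups}\label{apx:lattice}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Every stream acts on the disjoint union of the state sets. Take a stream whose action has the smallest image, append its negation, and repeat the result until its action is idempotent. The resulting stream $\pi$ has sum zero, its image $U$ still has the smallest possible size, and it fixes $U$ pointwise. For any stream $\omega$, the image of $\pi\omega\pi$ lies in $U$ and is no smaller than $U$. So $\omega\pi$ permutes $U$.

Let $\Gamma$ be the set of pairs consisting of the sum of a stream $\omega$ and the permutation of $U$ induced by $\omega\pi$. Concatenating streams shows that $\Gamma$ is closed under products. It is also closed under inverses, because the product of two pairs with opposite sums has finite order. Thus $\Gamma$ is a group that projects onto $\Z^n$. Let $\Gamma_0$ be the kernel of this projection. It is finite and normal, so $\Z^n=\Gamma/\Gamma_0$ acts on the $\Gamma_0$-orbits in $U$.

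Given $x$, choose a uniformly random element of $\Gamma$ with sum $x$, and use the stream $\pi\omega\pi$ for some $\omega$ that realizes it. Fix an automaton, and let $O$ be the orbit of the state it reaches after $\pi$. Its final state is uniform on the image of $O$ under $x$. This image depends only on $x+\Lambda$, where $\Lambda$ is the stabilizer of $O$ in $\Z^n$. Distinct images of $O$ are disjoint sets of states of this one automaton, so $\Lambda$ has index at most $2^s$.
\end{proof}

\end{document}
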